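\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.6cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ev}[1]{\langle#1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Bosonization of the Electron Gas in the Thermodynamic Limit:\\ Plasmons and the Dielectric Function}
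\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random-phase approximation predicts that the collective motion of a dense electron gas is that of a free Bose field, whose quanta include the plasmon. We derive this from the many-body Schr\"odinger equation with Coulomb interaction in three dimensions. The thermodynamic limit is taken before the high-density limit. The state is the exact ground state, or a Gibbs state at any temperature up to a fixed multiple of the Fermi temperature. On the scale of the screening length and the plasma period, all multi-time characteristic functions of the phase-space density fluctuations approach those of the Bose field. We also obtain Lindhard's dielectric function, and explicit states with any fixed number of plasmons.
\end{abstract}

\tableofcontents

\section{Introduction}
Hartree--Fock theory describes the excitations of the electron gas as independent particles and holes. Bohm and Pines \cite{BP53} realized that the long range of the Coulomb force changes this picture: charges are screened, and the density performs quantized oscillations, the plasmons. Their \emph{random-phase approximation (RPA)} was designed as a theory of this motion. It leads to the dielectric function of Lindhard \cite{Lin54} and, in the formulation of Sawada et al.\ \cite{SBFB57}, to a quadratic Hamiltonian for bosonic particle--hole pairs. The leading correlation energy \cite{GB57} is the zero-point energy of these bosons.

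In this paper we prove that the RPA describes the collective dynamics of jellium at high density, with errors that are uniform in the volume.

\medskip

We consider spin-$\frac12$ electrons on a torus of side $L$ and volume $\Omega=L^3$, in a uniform positive background. In units where $\hbar$, the mass and the Fermi momentum equal one, the density is $\bar\rho=1/(3\pi^2)$ and the Coulomb potential is
\[
v(x)=\frac{\kappa^2}{4\pi|x|},\qquad \kappa^2=4\pi\Big(\frac{4}{9\pi}\Big)^{1/3}r_s ,
\]
with $r_s$ the Wigner--Seitz radius. High density means $\kappa\ll1$. The screening length and the plasma period are both of order $1/\kappa$. On the fermionic Fock space, with number operator $\cN$, the Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_p\frac{p^2}{2}c_p^*c_p+\frac1{2\Omega}\sum_k\hat v(k)\big(\rho_k^*\rho_k-\cN\big),\qquad
\rho_k=\sum_pc^*_{p+k}c_p-\bar\rho\,\Omega\,\delta_{k,0}.
\end{equation}
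Momenta run over $(2\pi/L)\mathbb Z^3$, spin indices and spin sums are suppressed, and $\hat v(k)=\kappa^2/|k|^2$ for $k\ne0$. We set $\hat v(0)=\kappa^2L^2$. The term $k=0$ is then the capacitive energy of the net charge, and it fixes the density as $L\to\infty$. We write $\ev{\cdot}$ for the expectation in the Gibbs state $\Gamma=e^{-H/T}/\operatorname{tr}e^{-H/T}$. At $T=0$, $\Gamma$ is the normalized projection onto the ground states.

\medskip

Bosonization is exact in the one-dimensional Luttinger model \cite{ML65}. In three dimensions it was made rigorous by Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS20}, who used it to prove an upper bound on the correlation energy in the mean-field regime. In our units this regime is a box with $L$ of order $1/\kappa$. Matching lower bounds were obtained in \cite{BNPSS21,BPSS23,CHN23}, and for the Coulomb potential in \cite{CHN24}. The result closest to ours is \cite{BNPSS22}. It gives a norm approximation for the evolution of pair excitations of a trial state, in the mean-field regime and for potentials with compactly supported Fourier transform.

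The plasmon has so far been studied within effective theories: in effective pair Hamiltonians by Benedikter \cite{Ben21} and by Christiansen, Hainzl and Nam \cite{CHN22}, and in the Hartree equation by Nguyen and You \cite{NY23}. Its derivation from first principles is put forward as the ultimate goal in \cite{CHN22}. In the thermodynamic limit, the published results known to us concern the energy. They include the exchange term of jellium \cite{GS94,Sei06} and a recent RPA upper bound for smooth potentials \cite{BLPS26}.

\medskip

In infinite volume there is no gap and the equilibrium state contains infinitely many excitations, so it cannot be compared in norm with a trial state. We work directly with the exact state, and the proof has three steps.
\begin{enumerate}
\item The equilibrium (KMS) condition gives a virial inequality. From it we obtain a bound on the kinetic energy density of the excitations, of the expected order up to logarithms.
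\item We show that the Heisenberg equation of a collective field is the linearized Vlasov--Poisson equation, up to an error that is small unless the electric field is unusually large. Passivity of the Gibbs state prevents a local perturbation from producing such a field.
\item The equation of motion and the KMS condition force all modes of non-zero frequency to be Gaussian. A velocity averaging estimate shows that the remaining modes do not contribute.
\end{enumerate}
Several tools come from earlier work. We use the thermal representation of Araki and Wyss \cite{AW64} and the notion of passivity of Pusz and Woronowicz \cite{PW78}. The virial inequality is a relative of the energy--entropy inequalities \cite{AS77}. Bounding pair operators by the kinetic energy goes back to \cite{HPR20}, and the position-space approach to extensive bounds to \cite{FGHP21}. Splitting the Coulomb potential into two positive parts is a classical device, see \cite{GS94}. The formulation through Weyl operators follows the theory of quantum fluctuations \cite{GVV90}; a classical mean-field analogue is \cite{BH77}.

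\section{Main Result}
Set $\theta=T/\kappa$ and $\sigma=\kappa^2\sqrt{1+\theta}$. To a \emph{symbol} $g(k,p)$ on $\mathbb R^3\times\mathbb R^3$ we associate the collective field
\begin{equation}\label{eq:X}
X(g)=\frac{A(g)}{\sigma},\qquad A(g)=\frac1\Omega\sum_{k,p}g\Big(\frac k\kappa,\,p+\frac k2\Big)c^*_{p+k}c_p ,
\end{equation}
and its exact evolution $X_t(g)=e^{itH/\kappa}X(g)e^{-itH/\kappa}$. We call $g$ \emph{real} if $\overline{g(k,p)}=g(-k,p)$; then $X(g)$ is self-adjoint. A symbol $f=f(k)$ that does not depend on $p$ is called a \emph{density}. In that case $X(f)=\kappa(1+\theta)^{-1/2}\sum_j\check f(\kappa x_j)$, with $\check f$ the periodized inverse Fourier transform.

We next define the effective theory. Let $\ff(\xi)=(1+e^{\xi/T})^{-1}$, let $\mu$ be the chemical potential of the ideal gas of density $\bar\rho$, and put
\[
\di m(p)=-2(2\pi)^{-3}\,\ff'(p^2/2-\mu)\,\di p .
\]
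At $T=0$ this is $2(2\pi)^{-3}$ times the surface measure of the Fermi sphere. The linearized Vlasov--Poisson operator
\[
(\sL g)(k,p)=k\cdot p\;g(k,p)+\frac1{|k|^2}\int k\cdot p'\,g(k,p')\,\di m(p')
\]
is self-adjoint for the scalar product
\[
(g,h)=\int\Big\langle g(k,\cdot),\big(1+|k|^{-2}|1\rangle\langle1|\big)^{-1}h(k,\cdot)\Big\rangle_{L^2(m)}\frac{\di k}{(2\pi)^3}.
\]
The free Bose field with one-particle generator $\sL$ has the equilibrium two-point function
\[
\cC(g,h)=\frac1{1+\theta}\Big(g,\frac{\sL}{1-e^{-\sL/\theta}}\,h\Big).
\]
At $T=0$ the fraction is the positive part of $\sL$. Lindhard's dielectric function, in the long-wavelength scaling, is
\[
\epsilon(k,z)=1+\frac1{|k|^2}\int\frac{k\cdot p}{k\cdot p-z}\,\di m(p).
\]

In the following statements, $c>0$ and $N\in\mathbb N$ are universal constants, $T_0>0$ is arbitrary, and
\[
0<\kappa\le1,\qquad 0\le T\le T_0,\qquad R\ge2,\qquad L\ge L_0(\kappa,T_0).
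\]
An \emph{$R$-observable} is a smooth real symbol $g$, supported in $1/R\le|k|\le R$ and with $\norm{g}_{C^N}\le R$, which is either a density or supported in $|p|\le R$.

\begin{thm}[Bosonization]\label{thm:main}
Let $g_1,\dots,g_M$ be $R$-observables and $|t_1|,\dots,|t_M|\le R$. Then
\[
\Big|\big\langle e^{iX_{t_1}(g_1)}\cdots e^{iX_{t_M}(g_M)}\big\rangle
-\exp\Big(-\frac12\sum_j\cC(g_j,g_j)-\sum_{j<l}\cC\big(e^{it_j\sL}g_j,e^{it_l\sL}g_l\big)\Big)\Big|\le CR^N\kappa^c ,
\]
where $C$ depends only on $M$ and $T_0$.
\end{thm}

\begin{thm}[Dielectric Function]\label{thm:response}
Let the $R$-observable $f$ be a density, and let $\chi_f(t)=i(1+\theta)\ev{[X_t(f),X(f)]}$ be its exact response function. For $\operatorname{Im}z\ge1/R$,
\[
\Big|\int_0^\infty e^{izt}\chi_f(t)\,\di t-\int|f(k)|^2|k|^2\Big(1-\frac1{\epsilon(k,z)}\Big)\frac{\di k}{(2\pi)^3}\Big|\le C_{T_0}R^N\kappa^c .
\]
\end{thm}

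At $T=0$ we have
\begin{equation}\label{eq:lindhard}
\epsilon(k,z)=1+\frac1{\pi^2|k|^2}\Big(1-\frac z{2|k|}\log\frac{z+|k|}{z-|k|}\Big).
\end{equation}
On $(|k|,\infty)$ this function increases from $-\infty$ to $1$. Its zero $\omega(k)$ is the plasmon dispersion, with $\omega(k)^2=\bar\rho+\frac35|k|^2+O(|k|^4)$. For $F$ of norm one in $L^2(\di k/(2\pi)^3)$ put
\[
g_F(k,p)=\frac{F(k)}{\omega(k)-k\cdot p}\Big(\int\frac{k\cdot p'\,\di m(p')}{(\omega(k)-k\cdot p')^2}\Big)^{-1/2},\qquad|p|=1 ,
\]
and extend $g_F$ off the sphere by a fixed radial bump function. The operator creating $M$ plasmons with wave function $F$ is
\[
B_M(F)=\frac{\sqrt{e\,M!}}{2\pi}\int_0^{2\pi}e^{-iMs}\exp\big(e^{is}X(g_F)-e^{-is}X(g_F)^*\big)\,\di s .
\]

\begin{cor}[Plasmons]\label{cor:plasmon}
Let $T=0$ and let $E_0$ be the ground state energy. Let $F,F'$ be smooth, normalized, and supported in a fixed compact subset of $\mathbb R^3\setminus\{0\}$, with $C^N$-norms at most $R$. For fixed $M,M'$ and $|t|\le R$,
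\[
\big\langle B_M(F)^*\,e^{it(H-E_0)/\kappa}\,B_{M'}(F')\big\rangle=\delta_{M,M'}\,\ev{F,e^{it\omega}F'}^M+O(R^N\kappa^c).
\]
\end{cor}

\begin{rems}\
\begin{enumerate}
\item One may take $R$ to be a small power of $1/\kappa$. The results therefore cover a diverging number of plasma periods, and wave packets whose relative width in momentum tends to zero. In particular, for $F$ concentrated near $k_0$, the operator $B_M(F)$ turns the ground state into an approximate eigenstate of $H$ with energy $E_0+M\kappa\,\omega(k_0)$.
\item At $T=0$, let $S_f$ be the dynamic structure factor, $\ev{X(f)X_t(f)}=\int e^{its}S_f(\di s)$. The Laplace transform in Theorem \ref{thm:response} equals $\int2s(s^2-z^2)^{-1}S_f(\di s)$, and the $f$-sum rule fixes the mass of $s\,S_f(\di s)$. Hence this measure converges weakly as $L\to\infty$ and then $\kappa\to0$. For each $k$ the limit consists of the particle--hole continuum on $[0,|k|]$ and a sharp line at $\omega(k)$.
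\item At $z=i\lambda|k|$ the bracket in \eqref{eq:lindhard} is $1-\lambda\arctan(1/\lambda)$, the function in the correlation energy of \cite{BNPSS20}.
\item For $T\gg\kappa$ the commutators vanish in the limit. One obtains a classical Gaussian field with Debye--H\"uckel covariance $(g,h)$, transported by the linearized Vlasov--Poisson flow.
\item Theorem \ref{thm:main} gives convergence in distribution. We do not prove convergence of moments, and we do not exclude a contribution of rare events to $S_f$ near $s=0$. Nothing is claimed about $k\to0$ or $t\to\infty$ at fixed density. The exponent $c$ is not optimized.
\end{enumerate}
\end{rems}

\section{Excitations of the Fermi Sea}
We assume from now on that $\kappa$ is small and $T>0$. All estimates are uniform in $T$, so the case $T=0$ follows by letting $T\to0$ at fixed $L$. (The bosonic quantities converge by the resolvent formula \eqref{eq:res} below.) We write $\alpha\lesssim\beta$ for $\alpha\le C|\log\kappa|^C\beta$, and $\ev x=(1+|x|^2)^{1/2}$ for points and times. Notice that $\kappa^2\le\sigma\le C\kappa^{3/2}$ and $\sigma^2=\kappa^3(\kappa+T)$.

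\subsection{Thermal Particle--Hole Operators}
Let $\xi_p=p^2/2-\mu_L$ and $n_p=\ff(\xi_p)$, with $\mu_L$ fixed by $\sum_pn_p=\bar\rho\,\Omega$. Denote the corresponding quasi-free state by $\ev\cdot_0$, and Wick ordering with respect to it by $\wick{\ \cdot\ }$. Since $n_p$ is a superposition of indicator functions of balls, $\mu_L\to\mu$ and the Riemann sums below converge uniformly in $T$. We take $L$ so large that they can be replaced by integrals.

We regard $\Psi=\Gamma^{1/2}$ as a unit vector in the space of Hilbert--Schmidt operators, on which observables act by left multiplication. The Liouvillian $\cL=\kappa^{-1}[H,\cdot\,]$ acts both on vectors and on observables, and $\cL\Psi=0$. The maps $\tilde c^*_pY=(-1)^{\cN}Y(-1)^{\cN}c_p$ define a second family of fermions, anticommuting with the first. Hence
\[
a_p=\sqrt{1-n_p}\,c_p-\sqrt{n_p}\,\tilde c_p^*,\qquad b_p=\sqrt{n_p}\,c_p^*+\sqrt{1-n_p}\,\tilde c_p
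\]
satisfy the canonical anticommutation relations (CAR), and
\begin{equation}\label{eq:ph}
c_p=\sqrt{1-n_p}\,a_p+\sqrt{n_p}\,b_p^* .
\end{equation}
Wick ordering is normal ordering in $a$ and $b$. We measure the excitations by
\[
\cK=\sigma^2+\frac1\Omega\sum_pe_p\big(\norm{a_p\Psi}^2+\norm{b_p\Psi}^2\big),\qquad e_p=|\xi_p|+T+\kappa^2 .
\]
By translation and spin invariance the vectors $a_p\Psi$ are mutually orthogonal, and so are the $b_p\Psi$. Let $c_x^{>P}$ be the field at $x$ restricted to momenta $|p|>P$. From \eqref{eq:ph},
\begin{equation}\label{eq:high}
\norm{c_x^{>P}\Psi}\lesssim\cK^{1/2}/P\qquad\text{for }\tfrac12|\log\kappa|\le P\le1/\kappa .
\end{equation}

For a one-particle function let $\hat\varphi(p)=\int e^{-ipx}\varphi(x)\,\di x$ and $\norm\varphi_*=\norm\varphi_2+\norm{\hat\varphi}_\infty$. We write $d(\varphi)$ for the annihilating part of either $c(\varphi)$ or $c^*(\varphi)$. For a one- or two-body operator $B$, let $\norm B_\pi$ be the infimum of $\int\prod_i\norm{\varphi_i}_*$ over all representations of $B$ as an integral of products $c^*(\varphi_1)c(\varphi_2)$, respectively $c^*(\varphi_1)c^*(\varphi_2)c(\varphi_3)c(\varphi_4)$. By $\norm B_{\rm HS}$ we mean the Hilbert--Schmidt norm of the kernel.

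\begin{lem}[Bounds for Wick-Ordered Operators]\label{lem:wick}\
\begin{enumerate}
\item[(i)] $\norm{d(\varphi)d(\varphi')\Psi}\lesssim\cK^{1/2}\norm\varphi_*\norm{\varphi'}_*$.
\item[(ii)] Let $B$ be a one-body operator that changes momenta by at most $l$, where $\kappa\le l\le2$. Each of the four monomials $\sM$ in $a,b$ that make up $\wick B$ satisfies
\[
\norm{\sM\Psi}\lesssim\norm B_\pi\Big(\cK^{1/2}+l^{3/2}\big(l+T+\kappa^{-2}\cK\big)^{1/2}\Big).
\]
\item[(iii)] For a two-body operator, $\norm{\wick B\,\Psi}\lesssim\norm B_\pi\cK^{1/2}+\norm B_{\rm HS}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Split momentum space into the shells $\{D/2<e_p\le D\}$, $D=1,\frac12,\dots$, and the set $\{e_p>1\}$, to which we assign $D=2$. There are $O(|\log\kappa|)$ non-empty shells, and for $D\le1$ their volume is $O(D)$. For the part $\varphi_D$ of $\varphi$ in shell $D$, the CAR and orthogonality give
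\[
\norm{d(\varphi_D)}\le CD^{1/2}\norm\varphi_*,\qquad\norm{d(\varphi_D)\Psi}\le C(\cK/D)^{1/2}\norm\varphi_* .
\]
For each pair of shells, let the operator with the larger $D$ act first.

(ii) Normal-order $\sM^*\sM$. The term without contractions has two annihilators and two creators, so by (i) its expectation is $\lesssim\norm B_\pi^2\cK$. Write $B=\Omega^{-1}\sum\beta(k,p)c^*_{p+k}c_p$; then $|\beta|\le\norm B_\pi$. By orthogonality, a term with one contraction is bounded by $\Omega^{-2}\sum|\beta|^2\norm{d\,\Psi}^2$, where $d$ is the annihilator of the uncontracted leg. Since $e_p\geq\kappa^2$, this is at most $C\norm B_\pi^2l^3\kappa^{-2}\cK$. The term with two contractions is at most $\Omega^{-2}\sum|\beta|^2(1-n_{p+k})n_p\le C\norm B_\pi^2l^3(l+T)$.

(iii) Normal-order $\sM^*\sM$ for each monomial $\sM$. A term with $j$ contractions has $4-j$ creators and $4-j$ annihilators. If $j\le2$, apply (i) on both sides and bound the contractions and the other fields by $L^2$-norms. If $j=3$, apply Cauchy--Schwarz in the contracted indices and $\norm{d(\varphi)}\le\norm\varphi_2$; this gives $C\norm B_{\rm HS}^2$. The case $j=4$ has the same bound.
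\end{proof}

\subsection{A Virial Inequality}
Let $Q=H-\dG(\xi)$, and let $Q=\ev Q_0+Q_2+Q_4$ be its expansion into Wick polynomials of degree $0$, $2$ and $4$.

\begin{lem}[Virial Inequality]\label{lem:virial}
The number $I=-\Omega^{-1}\ev{Q_2+2Q_4}$ is non-negative, and $\cK\lesssim\sigma^2+I$.
\end{lem}
\begin{proof}
By the KMS condition there is a probability measure $\nu_p$ such that $\ff\,\nu_p$ is the spectral measure of $-\kappa\cL$ in $c_p\Psi$, and $(1-\ff)\nu_p$ is that of $\kappa\cL$ in $c_p^*\Psi$. Since $\Psi Y=e^{-\kappa\cL/2T}Y\Psi$,
\[
\norm{a_p\Psi}^2=\norm{b_p\Psi}^2=\int r_p^2\,\di\nu_p,\qquad r_p(s)=\sqrt{(1-n_p)\ff(s)}-\sqrt{n_p(1-\ff(s))}.
\]
With $J_p=[c_p,Q]$ we have $[c_p,H]=\xi_pc_p+J_p$, and therefore
\[
\int(s-\xi_p)\big(n_p-\ff(s)\big)\di\nu_p(s)=-\big\langle(1-n_p)c_p^*J_p-n_pJ_pc_p^*\big\rangle .
\]
Expand $J_p$ in Wick monomials. The contractions with $c_p^*$ cancel between the two products, and what remains is the Wick product of $c_p^*$ with $J_p$. Summing over $p$ counts the factors $c^*$ in each monomial of $Q$. The right-hand side thus sums to $\Omega I$.

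For the left-hand side we use the identity
\[
(s-\xi_p)\big(n_p-\ff(s)\big)=(s-\xi_p)\coth\Big(\frac{s-\xi_p}{4T}\Big)r_p(s)^2\ge\max\big(4T,|s-\xi_p|\big)\,r_p(s)^2 .
\]
The maximum is $\gtrsim|\xi_p|+T$ unless both $|\xi_p|>40T|\log\kappa|$ and $|s-\xi_p|<|\xi_p|/2$. In that case $r_p^2\le e^{-|\xi_p|/2T}$, which contributes $O(\kappa^{10})$ to $\cK$. The summand $\kappa^2$ in $e_p$ matters only for $|\xi_p|\le\kappa^2$, where it contributes $O(\kappa^4)$.
\end{proof}

\subsection{Bound on the Excitations}
Fix a radial Schwartz function $\chi\ge0$ with $\int\chi=1$, such that $\hat\chi\ge0$ is supported in the unit ball. For $\kappa\le q\le1$ define $V_q$ by $\hat V_q(k)=\kappa^2(1-\hat\chi(k/q))/|k|^2$. By Newton's theorem,
\begin{equation}\label{eq:Vq}
V_q\ge0,\qquad V_q(x)+|x||\nabla V_q(x)|\le C\kappa^2|x|^{-1}\ev{qx}^{-10}.
\end{equation}
Potentials are periodized without change of notation. Put
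\[
\cV_q=\sum_{i<j}V_q(x_i-x_j),\qquad S_q=\frac1{2\Omega}\sum_k\hat v(k)\hat\chi(k/q)\rho_k^*\rho_k\ge0 .
\]
Then
\begin{equation}\label{eq:split}
Q=S_q+\cV_q+\alpha_0+\alpha_1\rho_0+\alpha_2\rho_0^2/\Omega ,
\end{equation}
where the numbers $\alpha_1,\alpha_2$ stay bounded as $L\to\infty$.

\begin{prp}[A Priori Bound]\label{prp:apriori}
We have $\cK\lesssim\sigma^2$. There is a constant $C_0$ such that $\Omega^{-1}\ev{S_q}\lesssim\kappa^2q(q+T)$ for $\kappa|\log\kappa|^{C_0}\le q\le1$.
\end{prp}
\begin{proof}
We estimate the right-hand side of $\Omega I=\ev{Q_2}-2(\ev Q-\ev Q_0)$. Because $S_q\ge\kappa^2\rho_0^2/2L$, multiples of $\rho_0$ and $\rho_0^2/\Omega$ with bounded coefficients are controlled by an arbitrarily small multiple of $S_q$ plus $o(\Omega)$. We omit such terms. Set
\[
r=\sigma+\big(\kappa^2/q^2+\kappa^{1/2}\big)\cK^{1/2}.
\]

\emph{Exchange operator.} We have $Q_2=\mu_L\rho_0+\wick{\dG(\Sigma)}$ with $\Sigma(p)=-\Omega^{-1}\sum_{p'}\hat v(p-p')n_{p'}$. As $L\to\infty$, $\Sigma$ converges uniformly to a radial function of size $O(\kappa^2)$. Its modulus of continuity is $C\kappa^2s|\log s|$, as one sees by integrating $|k|^{-2}$ over a spherical shell of thickness $s$. Hence $|\Sigma(p)-\Sigma_*|\lesssim\kappa^2e_p$ for a constant $\Sigma_*$. By \eqref{eq:ph},
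\[
|\ev{\wick{c_p^*c_p}}|\le2\norm{a_p\Psi}^2+2\sqrt{n_p(1-n_p)}\,\norm{a_p\Psi}.
\]
Thus $Q_2$ contributes $\lesssim\kappa^2(\cK+\cK^{1/2})\le r\cK^{1/2}$ per volume.

\emph{Momentum cutoff.} Let $\Pi$ project onto $|p|\le|\log\kappa|$, and split $c_x=c_x^<+c_x^>$ accordingly. Let $\cV^<$ be $\cV_q$ with all fields replaced by $c^<$. Since $V_q\ge0$, we may drop its block on the orthogonal complement of the range of $\Pi\otimes\Pi$:
\begin{equation}\label{eq:block}
\cV_q\ge\cV^<+\operatorname{Re}\int c_x^{>*}B_xc_x^<\,\di x,\qquad B_x=\dG\big((1+\Pi)V_q(\cdot-x)\Pi\big).
\end{equation}
Decompose $V_q=\sum_l(V_l-V_{2l})+V_{l_0}$, with $l=q,2q,\dots<1$ and $1\le l_0<2$. The $l$-th piece has $L^1$-norm $O(\kappa^2/l^2)$ and Fourier support in $|k|\le2l$. We will use
\begin{equation}\label{eq:dyadic}
\sum_l\frac{\kappa^2}{l^2}\Big(\cK^{1/2}+l^{3/2}(l+T+\kappa^{-2}\cK)^{1/2}\Big)\lesssim r .
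\end{equation}
The operator $V_{l_0}\Pi$ has trace norm $\lesssim\kappa^2$. Indeed, with a smooth momentum cutoff $\Pi'$ satisfying $\Pi'\Pi=\Pi$, it is the product of the Hilbert--Schmidt operators $V_{l_0}\Pi'\ev x^2$ and $\ev x^{-2}\Pi$. The norm of $\dG(\cdot)$ is at most the trace norm. Lemma \ref{lem:wick}(ii) and \eqref{eq:dyadic} therefore give $\norm{\wick{B_x}\Psi}\lesssim r$.

The constant $\ev{B_x}_0$ does not contribute to \eqref{eq:block}, because $\int c_x^{>*}c_x^<\,\di x=0$. Moreover $\norm{c_x^<}\lesssim1$ and $\norm{[B_x,c_x^<]}\le2\norm{V_q\Pi\delta_0}_2\lesssim\kappa^2$. By \eqref{eq:high}, the last term of \eqref{eq:block} has expectation $\lesssim r\cK^{1/2}\Omega$ in absolute value.

\emph{Low momenta.} We expand $\cV^<$ in Wick polynomials. The constant is $\ev{\cV_q}_0+O(\kappa^{10}\Omega)$. The exchange term is bounded as above. The direct term is $O(\kappa^2/q^2)$ times $\rho_0-\wick{\dG(1-\Pi)}$, and is controlled by \eqref{eq:high}.

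It remains to bound $\int V_q(x-y)\,\wick{c_x^{<*}c_y^{<*}c_y^<c_x^<}\,\di x\,\di y$. By Lemma \ref{lem:wick}(i), the monomials with two creators and two annihilators contribute $\lesssim(\kappa/q)^2\cK$ per volume. In every other monomial, or in its adjoint, both fields at one point, say $y$, are annihilators. We apply Lemma \ref{lem:wick}(i) to them. To the $x$-integral of the other two fields we apply Lemma \ref{lem:wick}(ii) for each dyadic piece, and the operator norm for $V_{l_0}$. By \eqref{eq:dyadic} the result is $\lesssim r\cK^{1/2}$.

\emph{Conclusion.} Since $\Omega^{-1}\ev{S_q}_0\le C\kappa^2q(q+T)$, we have shown that
\[
I+\Omega^{-1}\ev{S_q}\lesssim\kappa^2q(q+T)+r\cK^{1/2}.
\]
Take $q=\kappa|\log\kappa|^{C_0}$ with $C_0$ large. Lemma \ref{lem:virial} then gives $\cK\lesssim\sigma^2$. Inserting this for general $q$ proves the second claim.
\end{proof}

In particular, for $2\le R\le\kappa^{-1/2}$,
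\begin{equation}\label{eq:density}
\Omega^{-2}\sum_{|k|\le R\kappa}\ev{\rho_k^*\rho_k}\lesssim R^4\sigma^2 .
\end{equation}

\section{Collective Fields}
We now fix
\[
q=\kappa^{1-\delta},\qquad\Lambda=\kappa^{-\delta'},\qquad0<\delta'\ll\delta\ll1 ,
\]
and write $\alpha\prec\beta$ for $|\alpha|\le\Lambda^C\beta$. The exponents $C$ here, and in factors $\kappa^{-C\delta}$, do not depend on $\delta,\delta'$. We choose $\delta$ so that $C\delta\le1/100$, and then $\delta'$ so that $\Lambda^C\le\kappa^{-\delta/2}$, for the finitely many exponents that occur.

A quantity is \emph{negligible} if it is bounded by $R^C\kappa^{c}$ for some $C,c>0$, and $\approx$ denotes equality up to negligible errors. We may assume $R\ge|\log\kappa|$. Anything bounded by a power of $R/\kappa$ is negligible once $R$ exceeds a fixed positive power of $1/\kappa$. So we may also assume that all powers $R^C$ below are at most $\Lambda$. Bounds on derivatives are meant up to a sufficiently high fixed order; each step loses only finitely many.

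Fix a smooth even function $0\le\zeta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\subsection{The Linear Flow}
A symbol is \emph{admissible} if it is supported in $1/R\le|k|\le R$ and $|\partial_k^\alpha\partial_p^\beta g|\le R^C\ev p^{|\alpha|}$. We write $g_t=e^{it\sL}g$, where the evolution equation is solved pointwise in $p$. Solving $(\sL-z)h=g$ gives
\begin{equation}\label{eq:res}
(\sL-z)^{-1}g=\frac{g-|k|^{-2}j_z}{k\cdot p-z},\qquad j_z(k)=\frac1{\epsilon(k,z)}\int\frac{k\cdot p\;g}{k\cdot p-z}\,\di m .
\end{equation}

\begin{lem}[Regularity of the Flow]\label{lem:flow}
If $g$ is admissible, so is $g_t$, with $R^C$ replaced by $(R\ev t)^C$. The flow preserves reality.
\end{lem}
\begin{proof}
Let $u=k\cdot p/|k|\in L^2(m)$, so that $\norm u^2=\bar\rho$. Since $m$ is even, $\epsilon=1+\ev{u,((k\cdot p)^2-z^2)^{-1}u}$. The formula for a rank-one perturbation gives
\[
1-1/\epsilon=\big\langle u,\big((k\cdot p)^2+|u\rangle\langle u|-z^2\big)^{-1}u\big\rangle ,
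\]
hence $|1/\epsilon|\le1+\bar\rho\,|\operatorname{Im}z|^{-2}$. As $m$ has Gaussian tails, $1-1/\epsilon$ and its $k$-derivatives are bounded by $(R/|\operatorname{Im}z|)^C\ev z^{-2}$ for $|\operatorname{Im}z|\le1$.

By \eqref{eq:res}, the Laplace transform of $j(t)=\int k\cdot p\,g_t\,\di m$ is $1/\epsilon$ times that of $\int k\cdot p\,e^{itk\cdot p}g\,\di m$. Inverting along $|\operatorname{Im}z|=1/\ev t$ bounds $j(t)$ and its $k$-derivatives by $(R\ev t)^C$. The claim follows from
\[
g_t=e^{itk\cdot p}g+i|k|^{-2}\int_0^te^{i(t-s)k\cdot p}j(s)\,\di s .\qedhere
\]
\end{proof}

\subsection{Approximate Weyl Relations}
The flow does not preserve compact support in $p$. We therefore work with
\[
Z(g)=X\big(\zeta(|p|/\Lambda)g\big),\qquad W(g)=e^{iZ(g)} .
\]
We call $A(g)$ \emph{regular} if $g$ is supported in $|k|,|p|\le C\Lambda$ and $g$ and its derivatives are $\prec1$; here $k=0$ is allowed. Thus $\sigma Z(g)$ is regular for admissible $g$.

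Let $w$ be the periodization of $\kappa^3w_0(\kappa x)$, where $w_0=\chi*\ev\cdot^{-4}$. Then $0<w\le C\kappa^3$ and $|\nabla w|\le C\kappa w$. By Poisson summation, the kernel of a regular operator $A=\dG(\sa)$ satisfies
\begin{equation}\label{eq:kernel}
\sa(x,x')\prec w(x)\ev{x-x'}^{-10}.
\end{equation}
In $A=\int\sa(x,x')c_x^*c_{x'}\,\di x\,\di x'$ we may restrict both fields to momenta $O(\Lambda)$. Consequently
\begin{equation}\label{eq:reg}
\norm A\le\norm A_\pi\prec1,\qquad\norm{[\dG(u),A]}\prec\norm{\nabla u}_\infty ,
\end{equation}
for every function $u(x)$ with Fourier support in the unit ball.

If $A(g)$ is regular, and $A(h)$ is regular or $h$ is an admissible density, then
\begin{equation}\label{eq:comm}
\kappa^{-4}[A(g),A(h)]\ \text{ is regular.}
\end{equation}
Indeed, the symbol of the commutator is $\Omega^{-1}$ times the sum, at fixed $k+l$, of
\[
g\big(\tfrac k\kappa,p+\tfrac l2\big)h\big(\tfrac l\kappa,p-\tfrac k2\big)-g\big(\tfrac k\kappa,p-\tfrac l2\big)h\big(\tfrac l\kappa,p+\tfrac k2\big).
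\]
The sum yields a factor $\kappa^3$ and the difference a factor $\kappa$.

A \emph{displaced state} is a vector $\Phi=W(g)W(g')\Psi$ with $g,g'$ real and admissible.

\begin{lem}[Displaced States]\label{lem:displaced}
Lemma \ref{lem:wick} holds for displaced states $\Phi$, with $\sigma^2$ in place of $\cK$ and $\prec$ in place of $\lesssim$. In particular $\norm{\wick A\,\Phi}\prec\sigma$ for regular $A$. Moreover $\norm{c_x^{>P}\Phi}\lesssim\sigma/P$ for $|\log\kappa|\le P\le\Lambda$.
\end{lem}
\begin{proof}
The unitary $U=W(g)W(g')$ is the second quantization of $\mathsf u=e^{i\mathsf z}e^{i\mathsf z'}$. In the plane wave basis, $\mathsf z$ and $\mathsf z'$ have absolute row and column sums $\prec\kappa^3/\sigma\le\kappa$, and they change momenta by at most $R\kappa$.

We have $U^*d(\varphi)U=d(\varphi)+r(\varphi)$, where $r(\varphi)$ is $c((\mathsf u^*-1)(1-n)\varphi)$ or $c^*((\mathsf u^*-1)n\varphi)$. Let $\norm\varphi_*=\norm{\varphi'}_*=1$. Then $\norm{r(\varphi)}\prec\kappa$ and $\norm{d(\varphi)\Psi}\lesssim\sigma/\kappa$. Hence $\norm{d(\varphi)d(\varphi')\Phi}\prec\sigma+|\{d(\varphi),r(\varphi')\}|$. The anticommutator either vanishes or is a matrix element of $\mathsf u^*-1$ between functions carrying the factors $1-n$ and $n$. Its part linear in $\mathsf z,\mathsf z'$ is $\prec(\kappa^3/\sigma)(\kappa+T)=\sigma$, and the rest is $\prec\kappa^2\le\sigma$. This proves (i), and (iii) follows as before.

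In (ii), the terms with one contraction acquire an additional error $\prec\kappa^2\norm B_{\rm HS}^2\le C\kappa^2l^3\norm B_\pi^2$, which is covered by the stated bound.

Finally, $U^*c_x^{>P}U=c(\varphi)$ with $\norm{\hat\varphi}_\infty\le2$. Only terms of very high order in the power series of $\mathsf u$ reach $|p|\le P/2$, so $|\hat\varphi|\le\kappa^{10}$ there. Now use \eqref{eq:high}.
\end{proof}

\begin{lem}[Approximate Commutation Relations]\label{lem:ccr}
Let $g,h$ be admissible and $g$ real. Let $U=W(g)$, or $U=e^{iX(g)}$ if $g$ is a density. Then
\begin{equation}\label{eq:Ucomm}
(1+\theta)\ev{[U,Z(h)]}\approx i\,(g,\sL h)\,\ev U .
\end{equation}
If $h$ is also real, then, in norm,
\begin{equation}\label{eq:weyl}
W(g)W(h)\Psi\approx\exp\Big(-\frac{(g,\sL h)}{2(1+\theta)}\Big)W(g+h)\Psi .
\end{equation}
\end{lem}
\begin{proof}
For a smooth function $G(p)$ with polynomially bounded derivatives, Taylor expansion and integration by parts give
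\begin{equation}\label{eq:taylor}
\frac1\Omega\sum_pn_p\big(G(p+\kappa k/2)-G(p-\kappa k/2)\big)=\kappa\int k\cdot p\;G\,\di m+O(\kappa^2).
\end{equation}
By \eqref{eq:comm}, $(1+\theta)[Z(g),Z(h)]$ is regular. By \eqref{eq:taylor}, its expectation in $\ev\cdot_0$ is
\[
\iint\bar g\;k\cdot p\;h\,\di m\,\frac{\di k}{(2\pi)^3}=(g,\sL h),
\]
up to an error $\prec\kappa$. By Lemma \ref{lem:displaced} it acts on displaced states as this number, up to an error $\prec\kappa$. Its commutator with $Z(g)$ has norm $\prec\kappa^4/\sigma\le\kappa^2$. The same holds with $X(g)$ in place of $Z(g)$ for densities. Expanding $U^*Z(h)U$ to first order proves \eqref{eq:Ucomm}.

Let $\Theta(s)=W(-sg-sh)W(sg)W(sh)\Psi$. The same estimates give
\[
\Theta'(s)\approx-s(1+\theta)^{-1}(g,\sL h)\,\Theta(s).
\]
Since $(g,\sL h)$ is imaginary for real $g,h$, integration proves \eqref{eq:weyl}.
\end{proof}

\subsection{Modes of Small Frequency}
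Slow modes come from momenta $p$ almost orthogonal to $k$. They correspond to the patches near the equator in \cite{BNPSS20}.

\begin{lem}[Velocity Averaging]\label{lem:slow}
Let $g$ be admissible, $\kappa^{1/2}\le\eta\le1$, and $h=\eta(\sL\pm i\eta)^{-1}g$. Then
\[
\norm{Z(h)\Psi}^2+\norm{Z(h)^*\Psi}^2+(h,h)\le R^C\eta .
\]
\end{lem}
\begin{proof}
Since $\epsilon(k,\pm i\eta)\ge1$, formula \eqref{eq:res} gives
\[
|\partial_p^\beta h|\le R^C(R/\eta)^{|\beta|}\gamma(k,p),\qquad\gamma(k,p)=\frac\eta{|k\cdot p|+\eta}.
\]
The bound on $(h,h)$ follows, because $k\cdot p/|k|$ has a bounded density under $m$.

Split both fields in $\sigma Z(h)$ according to \eqref{eq:ph} and into the shells used for Lemma \ref{lem:wick}(i). This produces $O(|\log\kappa|^2)$ normal-ordered monomials $\sM$. The difference $\norm{\sM\Psi}^2-\norm{\sM^*\Psi}^2$ contains only contracted terms. As in Lemma \ref{lem:wick}(ii), those with one contraction are at most $R^C\kappa\sigma^2$. The one with two contractions is at most $R^C\kappa^3(\kappa+T)\eta=R^C\sigma^2\eta$; to see this, integrate $(1-n_{p+k})n_p$ first over the plane orthogonal to $k$. Passing to the adjoint if necessary, we may thus assume that the field in the shell with the larger $D$ is an annihilator.

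Write $\sM=\Omega^{-1}\sum_k\sM_k$, with $k$ the momentum transfer. By translation invariance, $\norm{\sM\Psi}^2=\Omega^{-2}\sum_k\norm{\sM_k\Psi}^2$. Divide the momentum space of one leg into cubes of side $\eta'=\eta/R$ and centers $p_\alpha$. The other leg then lies in the tripled cube. Extend the symbol smoothly from each cube and expand it in a Fourier series in $p$. This gives
\[
\sM_k=\sum_\alpha\sum_{j\in\mathbb Z^3}h_{\alpha j}(k)\,\sM_k^{\alpha j},\qquad|h_{\alpha j}(k)|\le R^C\ev j^{-4}\gamma(k/\kappa,p_\alpha),
\]
where $\sM^{\alpha j}_k$ has a $k$-independent multiplier of modulus at most one on each leg.

Put $w_\alpha=\eta'^3/(e_{p_\alpha}+\eta')$. The part of the tripled cube with $e_p\le D$ has volume at most $Cw_\alpha D$. Let $\cK_\alpha$ be the contribution of the tripled cube to the sum defining $\cK$. Summed over all $k$, the operator $\Omega^{-1}\sum_k\sM_k^{\alpha j}$ is a product of two fields. The proof of Lemma \ref{lem:wick}(i) therefore yields
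\[
\Omega^{-2}\sum_k\norm{\sM_k^{\alpha j}\Psi}^2\le Cw_\alpha\cK_\alpha .
\]
(On cubes with $e_{p_\alpha}\ge1$, use the volume $C\eta'^3$ and $e_p\ge e_{p_\alpha}/C$.) By Cauchy--Schwarz in $\alpha$ and $j$,
\[
\norm{\sM\Psi}^2\le R^C\cK\sup_{1/R\le|k|\le R}\sum_\alpha\gamma(k,p_\alpha)^2w_\alpha
\le R^C\sigma^2\sup_{1/R\le|k|\le R}\int_{|p|\le3\Lambda}\frac{\gamma(k,p)^2}{e_p+\eta'}\,\di p .
\]
The integral over the plane orthogonal to $k$ is $O(|\log\kappa|)$, and the remaining one is $O(\eta/|k|)$.
\end{proof}

\section{The Equation of Motion}
\subsection{Estimating the Nonlinear Terms}
We introduce a local density and the long-range electric field,
\[
\cN_y=\sum_jw(x_j-y),\qquad E_y=\frac1\Omega\sum_{l\ne0}il\,\hat v(l)\hat\chi(l/q)e^{ily}\rho_{-l}=\sum_ju(y-x_j).
\]
We have $\norm{\nabla u}_\infty\le C\kappa^2q^3$, $\norm{\nabla u}_2^2\le C\kappa^4q^3$ and $\norm{E_y\Psi}^2\le2\kappa^2\ev{S_q}/\Omega$. By Proposition \ref{prp:apriori} and \eqref{eq:reg}, for admissible $g$ and displaced states $\Phi$,
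\begin{equation}\label{eq:E}
\norm{[E_y,Z(g)]}+\norm{E_y\Phi}\prec\kappa^{1-C\delta}\sigma .
\end{equation}
We call a unit vector $\Xi$ \emph{calm} if, for all $y$ and each component $E$ of $E_y$,
\begin{equation}\label{eq:calm}
\ev{\Xi,\cN_y\Xi}\le1+\bar\rho\,\norm{w_0}_1,\qquad\norm{(1-\zeta(E/\sigma))\Xi}\le\kappa^{1/4}.
\end{equation}

\begin{prp}[Linearized Equation of Motion]\label{prp:eom}
Let $g$ be admissible and $f$ an admissible density. If $\Xi$ is calm and $\Phi$ is a displaced state, then $\ev{\Xi,Y\Phi}$ is negligible for
\[
Y=X(f)-Z(f)\qquad\text{and for}\qquad Y=\cE(g):=\cL Z(g)-Z(\sL g).
\]
\end{prp}
\begin{proof}
\emph{High momenta.} The function $1-\zeta(|p|/\Lambda)$ is the Fourier transform of a measure whose total variation is bounded uniformly in $\Lambda$. Hence $\sigma(X(f)-Z(f))$ is a superposition, with bounded total weight, of operators
\[
\int F(x+y/2)\,c_x^*c_{x+y}^{>\Lambda/2}\,\di x,\qquad|F|\le R^Cw .
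\]
Cauchy--Schwarz, the first condition in \eqref{eq:calm} and Lemma \ref{lem:displaced} bound their matrix elements by $R^C\sigma/\Lambda$. This proves the first claim.

For the second, let $A=\sigma Z(g)=A(G)=\dG(\sa)$. The kinetic energy gives exactly $[\dG(\xi),A]=\kappa A(k\cdot p\,G)$, and $\rho_0$ commutes with $A$. We will show that $[S_q+\cV_q,A]$ agrees with the direct term
\begin{equation}\label{eq:direct}
\frac1\Omega\sum_{k\ne0}\hat v(k)\,\ev{[\rho_{-k},A]}_0\,\rho_k
\end{equation}
up to matrix elements that are $\kappa\sigma$ times a negligible quantity. This suffices. Indeed, by \eqref{eq:taylor} the direct term is $\kappa\sigma X(f+f')$, where $f=|k|^{-2}\int k\cdot p\,g\,\di m$ and $f'$ is a density whose derivatives are $\prec\kappa$. The first claim and Lemma \ref{lem:displaced} allow us to replace $X(f+f')$ by $Z(f)$.

\emph{Long-range part.} We have $[S_q,A]=(2\Omega)^{-1}\sum_{l\ne0}\hat v(l)\hat\chi(l/q)\{\rho_{-l},[\rho_l,A]\}$. The commutator $[\rho_l,A]$ has coefficients
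\[
G\big(\tfrac k\kappa,p-\tfrac l2\big)-G\big(\tfrac k\kappa,p+\tfrac l2\big)=-l\cdot\int_{-1/2}^{1/2}\nabla_pG\big(\tfrac k\kappa,p+sl\big)\di s .
\]
Moving the factor $l$ onto $\rho_{-l}$ gives
\[
[S_q,A]=\frac12\int\{E_y,Y_y\}\,\di y ,
\]
with a sum over the three components. The symbol of $Y_y$ at $(k/\kappa,p)$ is
\[
\frac i\Omega\sum_le^{-ily}\zeta(|l|/q)\int_{-1/2}^{1/2}\nabla_pG\big(\tfrac{k-l}\kappa,p+sl\big)\di s .
\]
By Poisson summation, $Y_y/w(y)$ obeys the bounds for regular operators up to a factor $\kappa^{-C\delta}$. The constant $\ev{Y_y}_0$ produces \eqref{eq:direct} with $\hat v(k)\hat\chi(k/q)$ in place of $\hat v(k)$. By \eqref{eq:reg}, reordering $E_y$ and $Y_y$ costs $\prec\kappa^{5-C\delta}w(y)$.

In the remaining term $\ev{\Xi,E\,\wick{Y_y}\Phi}$ we insert $\zeta(E/\sigma)+(1-\zeta(E/\sigma))$ on the left. Lemma \ref{lem:displaced}, \eqref{eq:E} and \eqref{eq:calm} give
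\[
|\ev{\Xi,E\,\wick{Y_y}\Phi}|\le2\sigma\norm{\wick{Y_y}\Phi}+\kappa^{1/4}\norm{E\,\wick{Y_y}\Phi}\prec\kappa^{-C\delta}\big(\sigma^2+\kappa^{5/4}\sigma\big)w(y).
\]
The integral over $y$ is $\prec\kappa^{1/4-C\delta}\,\kappa\sigma$, as required.

\emph{Short-range part.} For a potential $V$ write $V_{(y)}=V(\cdot-y)$. Then
\[
[\cV_q,A]=\int c_y^*\,\dG\big([V_{q,(y)},\sa]\big)\,c_y\,\di y .
\]
Split $V_q=V'+V''$ with $\hat V'=\zeta(|k|/10\Lambda)\hat V_q$. From \eqref{eq:Vq} and the explicit form of $\hat V''$,
\[
\nabla V'(x)\prec\kappa^2\ev x^{-2}\ev{qx}^{-10},\qquad V''(x)\prec\kappa^2|x|^{-1}\ev x^{-10}.
\]
With \eqref{eq:kernel} it follows that $[V_{q,(y)},\sa]$ has trace norm $\prec(\kappa^2/q)w(y)$. Let now $\Pi$ project onto $|p|\le\Lambda$, and split $c_y=c_y^<+c_y^>$ accordingly. By Cauchy--Schwarz, as in the first step, replacing $c_y$ by $c_y^<$ costs
\begin{equation}\label{eq:cost}
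\prec(\kappa^2/q)\,\sigma=\kappa^\delta\,\kappa\sigma .
\end{equation}

Consider the resulting two-body operator $B$ with potential $V'$. All four fields have momenta $O(\Lambda)$, and by \eqref{eq:kernel}
\[
\norm B_\pi\prec\norm{\nabla V'}_1\prec\kappa^2/q,\qquad\norm B_{\rm HS}\prec\kappa^{3/2}\norm{\nabla V'}_2\prec\kappa^{7/2}.
\]
Expand $B$ in Wick polynomials.
\begin{itemize}
\item The constant vanishes, because $G(0,p)=0$.
\item Contracting the two fields at $y$ gives the commutator of $\sa$ with a constant, which vanishes.
\item Contracting the two fields in $\dG$ gives \eqref{eq:direct} with $\hat V_q$ in place of $\hat v$, after we restore $c_y$ at the cost \eqref{eq:cost}.
\item The two exchange contractions give one-body operators with $\norm\cdot_\pi\prec\kappa^2/q$, which change momenta by at most $R\kappa$. By Lemma \ref{lem:displaced} they obey \eqref{eq:cost}.
\item By the same lemma, $\norm{\wick B\,\Phi}\prec\kappa^2\sigma/q+\kappa^{7/2}\le(\kappa^\delta+\kappa^{1/2})\kappa\sigma$.
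\end{itemize}

The potential $V''$ transfers momenta of at least $10\Lambda$. Its contribution is therefore
\[
\int c_x^{>*}\,\dG(V''_{(x)}\Pi)\,c(\sa^*\delta_x)\,\di x-\int c^*(\sa\delta_x)\,\dG(V''_{(x)}\Pi)\,c_x^>\,\di x .
\]
As in Proposition \ref{prp:apriori}, $V''\Pi$ has trace norm $\prec\kappa^2$. Also $\norm{\sa\delta_x}_2+\norm{\sa^*\delta_x}_2\prec w(x)$. So the second integral, applied to $\Phi$, has norm $\prec\kappa^2\sigma$. For the first, put $\Theta_x=\dG(V''_{(x)}\Pi)c(\sa^*\delta_x)\Phi$. The CAR give
\[
\Big\|\int c_x^{>*}\Theta_x\,\di x\Big\|^2\le\int\norm{\Theta_x}^2\di x+\iint\norm{c^>_{x'}\Theta_x}\,\norm{c_x^>\Theta_{x'}}\,\di x\,\di x' .
\]
Here $\norm{\Theta_x}\prec\kappa^2w(x)$. Since $[c^>_{x'},\dG(V''_{(x)}\Pi)]=V''(x'-x)c^<_{x'}$, we also have
\[
\norm{c^>_{x'}\Theta_x}\prec w(x)\big(\kappa^2\sigma+|V''(x'-x)|\big).
\]
The first integral thus has norm $\prec\kappa^{7/2}+\kappa^2\sigma\le2\kappa^{1/2}\,\kappa\sigma$.
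\end{proof}

\subsection{Absence of Large Fields}
Proposition \ref{prp:eom} will be applied to vectors $\Xi$ that have evolved under the exact dynamics.

\begin{lem}[Evolved States Are Calm]\label{lem:calm}
Let each of $U,U'$ be of the form $W(g)$ or $e^{iX(f)}$, with $g$ a real admissible symbol and $f$ a real admissible density. Then $U'e^{it\cL}U\Psi$ is calm for $|t|\le R^C$.
\end{lem}
\begin{proof}
Conjugation with $W(g)$ changes $\cN_y$ by an operator of norm $\prec\kappa^2$, and $\zeta(E/\sigma)$ by one of norm $\prec\kappa^{1-C\delta}$. This follows from \eqref{eq:reg} and \eqref{eq:E}, writing $\zeta$ as a Fourier integral. The unitary $e^{iX(f)}$ commutes with both operators. Together with \eqref{eq:density}, \eqref{eq:E} and Chebyshev's inequality, this proves the claim for $t=0$, with room to spare. It also reduces the general case to $U'=1$.

The excess energy $\Delta=\ev{U^*HU}-\ev H$ satisfies $\Delta\prec\kappa$. For $U=e^{iX(f)}$ it equals $\frac12\ev{|\nabla X(f)|^2}\le R^C\kappa$, where $\nabla$ acts on all particle coordinates. For $U=W(g)$,
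\[
\Delta=i\kappa\int_0^1\ev{W(sg)\Psi,(\cL Z(g))W(sg)\Psi}\,\di s ,
\]
and Proposition \ref{prp:eom} applies by the case $t=0$.

Let $\ev\cdot_t$ be the expectation in $e^{it\cL}U\Psi$, and let $G$ be a real Lipschitz function of the particle positions. No unitary lowers the energy of $\Gamma$, and energy is conserved. Hence, for all real $s$,
\[
0\le\ev{e^{-isG}He^{isG}}_t-\ev H=\Delta+s\ev{i[H,G]}_t+\tfrac{s^2}2\ev{|\nabla G|^2}_t .
\]
It follows that
\begin{equation}\label{eq:passive}
\Big|\frac\di{\di t}\ev G_t\Big|\le\kappa^{-1}\big(2\Delta\,\ev{|\nabla G|^2}_t\big)^{1/2}.
\end{equation}
For $G=\cN_y$ we have $|\nabla G|^2\le C\kappa^5\cN_y$. Thus $\ev{\cN_y}_t^{1/2}$ changes at a rate $\prec\kappa^2$, which proves the first condition in \eqref{eq:calm}.

For $G=|E|$ we have $|\nabla G|^2\le\sum_j|\nabla u(y-x_j)|^2$. Since $\hat u$ is supported in $|k|\le q$, convolution with a reproducing kernel and Cauchy--Schwarz give $|\nabla u|^2\le C\kappa^{-3\delta}\,w*|\nabla u|^2$. Hence $\ev{|\nabla G|^2}_t\le C\kappa^{7-C\delta}$. By \eqref{eq:E} and \eqref{eq:passive},
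\[
\ev{|E|}_t\prec\kappa^{1-C\delta}\sigma+|t|\kappa^{3-C\delta}\prec\kappa^{1-C\delta}\sigma .
\]
Markov's inequality gives the second condition.
\end{proof}

For arbitrary $t$, the proof gives $\ev{\cN_y}_t\le C\ev t^2$. If the second condition in \eqref{eq:calm} is not used, the matrix elements in Proposition \ref{prp:eom} are then still bounded by $(\ev t/\kappa)^C$. For both operators $Y$ there, we conclude that
\begin{equation}\label{eq:allt}
|\ev{e^{it\cL}U\Psi,Y\Psi}|\le(R\ev t)^C\kappa^c\qquad\text{for all }t\in\mathbb R .
\end{equation}

\section{Convergence to the Bose Field}
\subsection{Norm Approximation of the Dynamics}
\begin{prp}[Evolution of Coherent States]\label{prp:dyn}
Let $g$ be real and admissible, $f$ a real admissible density, and $|t|\le R^C$. Then, in norm,
\[
e^{it\cL}W(g)\Psi\approx W(g_t)\Psi,\qquad e^{iX(f)}W(g)\Psi\approx W(f)W(g)\Psi .
\]
\end{prp}
\begin{proof}
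All four vectors are normalized, so it suffices to show that the overlaps are $\approx1$. By Duhamel's formula,
\[
\frac\di{\di t}\big\langle e^{it\cL}W(g)\Psi,W(g_t)\Psi\big\rangle=\int_0^1\big\langle W(-sg_t)e^{it\cL}W(g)\Psi,\;\cE(g_t)\,W((1-s)g_t)\Psi\big\rangle\,\di s .
\]
This is negligible by Proposition \ref{prp:eom} and Lemmas \ref{lem:flow} and \ref{lem:calm}. For the second claim, differentiate $\ev{e^{isX(f)}W(g)\Psi,W(sf)W(g)\Psi}$ in $s$. The derivative is a matrix element of $X(f)-Z(f)$ between a calm vector and a displaced state.
\end{proof}

\subsection{Identification of the Equilibrium State}
Let $U$ and $g$ be as in Lemma \ref{lem:ccr}, and let $h$ be admissible. We have
\[
e^{it\cL}Z(h)-Z(h_t)=i\int_0^te^{i(t-s)\cL}\cE(h_s)\,\di s .
\]
By \eqref{eq:allt}, the expectation of $U$ times this difference is at most $(R\ev t)^C\kappa^c$. (When $|t|$ exceeds a small power of $1/\kappa$, use the operator norms of $Z(h)$ and $Z(h_t)$ instead.) Let $\psi$ be the Fourier transform of a complex measure whose absolute moments, up to a sufficiently high fixed order, are at most $R^C$. Then
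\begin{equation}\label{eq:inter}
\ev{U\,\psi(\cL)Z(h)}\approx\ev{U\,Z(\psi(\sL)h)} .
\end{equation}
Taking adjoints gives the same statement with $U$ on the right. We combine this with the KMS condition, in the form
\begin{equation}\label{eq:kms}
(1+\theta)\ev{[U,Y]}=\ev{\{U,\tau(\cL)Y\}},\qquad\tau(x)=(1+\theta)\tanh\frac x{2\theta}.
\end{equation}

\begin{lem}[Commutators at Different Times]\label{lem:time}
Let $\psi$ be smooth, supported in $|x|\le R^C$, and bounded by $R^C$ together with its derivatives. Then
\[
(1+\theta)\ev{[U,\psi(\cL)Z(h)]}\approx i\,\big(g,\sL\psi(\sL)h\big)\ev U .
\]
If $h$ is a density, $Z(h)$ may be replaced by $X(h)$.
\end{lem}
\begin{proof}
Put $h'=\psi(\sL)h$. Both $h'$ and $\sL h'$ are admissible, by Lemma \ref{lem:flow}. In view of \eqref{eq:Ucomm}, it suffices to replace $\psi(\cL)Z(h)$ by $Z(h')$. For $\theta\le1$ this is \eqref{eq:inter}.

For $\theta>1$, the function $\tau\psi$ satisfies the same assumptions as $\psi$. Moreover, the partial fraction expansion of $\tanh$ shows that $\tau_1(x)=\tau(x)/x$ is the Fourier transform of a positive measure whose moments are bounded uniformly in $\theta>1$. Using \eqref{eq:kms}, \eqref{eq:inter} twice, and then \eqref{eq:allt},
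\begin{align*}
(1+\theta)\ev{[U,\psi(\cL)Z(h)]}&\approx\ev{\{U,Z(\tau(\sL)h')\}}\approx\ev{\{U,\tau_1(\cL)Z(\sL h')\}}\\
&\approx\ev{\{U,\tau(\cL)Z(h')\}}=(1+\theta)\ev{[U,Z(h')]}.
\end{align*}
The last claim follows from \eqref{eq:allt} with $Y=X(h)-Z(h)$, integrated against the Fourier transform of $\psi$ if $\theta\le1$ and of $\tau\psi$ if $\theta>1$.
\end{proof}

\begin{prp}[Gaussian Fluctuations]\label{prp:gauss}
For real admissible $g$ we have $\ev{W(g)}\approx e^{-\cC(g,g)/2}$.
\end{prp}
\begin{proof}
Let $U=W(sg)$ with $0\le s\le1$. Then $\frac\di{\di s}\ev U=\frac i2\ev{\{U,Z(g)\}}$. We decompose $Z(g)$ in frequency by $1=\psi_1+\psi_2+\psi_3$, where
\[
\psi_1(x)=\zeta(x/\eta),\qquad\psi_3(x)=1-\zeta(\eta x).
\]
The preceding results will be used with $R/\eta$ in place of $R$, which gives errors $(R/\eta)^C\kappa^c$. We take $\eta$ to be such a small positive power of $\kappa$ that these are negligible. Errors $R^C\eta^{1/2}$ are then negligible as well.

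\emph{Low frequencies.} Let $h=\eta(\sL-i\eta)^{-1}g$ and $\tilde\psi(x)=\psi_1(x)(x-i\eta)/\eta$. Then $\tilde\psi(\sL)h=\psi_1(\sL)g$ and $|\tilde\psi|\le3$. Two applications of \eqref{eq:inter} give
\[
\ev{\{U,\psi_1(\cL)Z(g)\}}\approx\ev{\{U,\tilde\psi(\cL)Z(h)\}}.
\]
By Lemma \ref{lem:slow} this is at most $R^C\eta^{1/2}$.

\emph{High frequencies.} By \eqref{eq:inter} we may replace $\psi_3(\cL)Z(g)$ by $Z(\psi_3(\sL)g)$. The symbol $\psi_3(\sL)g$ is the integral of $g-g_t$ against a Schwartz weight of width $\eta$. We split it by the cutoff $\zeta(|p|/2|\log\kappa|)$. The inner part and its derivatives are at most $R^C\eta$, so it contributes at most $R^C\eta$, by Lemma \ref{lem:wick}(ii). In the outer part both fields have momenta larger than $|\log\kappa|$. Letting one of them act on each side, \eqref{eq:kernel} and Lemma \ref{lem:displaced} bound its contribution by $\Lambda^C\sigma^{-1}\sigma^2$.

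\emph{Intermediate frequencies.} The function $\psi=\psi_2/\tau$ satisfies the assumptions of Lemma \ref{lem:time}, with $R/\eta$ in place of $R$, uniformly in $\theta$. With \eqref{eq:kms},
\[
\ev{\{U,\psi_2(\cL)Z(g)\}}\approx is\,\Big(g,\frac{\sL}{\tau(\sL)}\psi_2(\sL)g\Big)\ev U .
\]
Since $0\le x/\tau(x)\le C(1+|x|)$, replacing $\psi_2$ by $1$ on the right costs at most $C(h,h)+C\eta(\sL g,\sL g)\le R^C\eta$. The spectral measure of $\sL$ in a real symbol is even, so $(g,\sL\tau(\sL)^{-1}g)=2\cC(g,g)$.

We conclude that $\frac\di{\di s}\ev{W(sg)}\approx-s\,\cC(g,g)\ev{W(sg)}$. Since $\cC(g,g)\ge0$, integration proves the claim.
\end{proof}

\subsection{Proof of the Main Results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h$ be real and admissible, and let $g$ be an $R$-observable. If $g$ is not a density, then $X(g)=Z(g)$. Proposition \ref{prp:dyn} and \eqref{eq:weyl} give, in norm,
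\begin{align*}
e^{iX_t(g)}W(h)\Psi&=e^{it\cL}e^{iX(g)}e^{-it\cL}W(h)\Psi\approx e^{it\cL}W(g)W(h_{-t})\Psi\\
&\approx\exp\Big(-\frac{(g_t,\sL h)}{2(1+\theta)}\Big)W(g_t+h)\Psi .
\end{align*}
Apply this $M$ times, starting from $h=0$. The errors add, since all factors are unitary. Then apply Proposition \ref{prp:gauss} to $\sum_je^{it_j\sL}g_j$. The stated exponent follows from the identity $\cC(g,h)-\cC(h,g)=(1+\theta)^{-1}(g,\sL h)$ for real $g,h$, and from the invariance of $\cC$ under the flow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:response}]
We use the $f$-sum rule to pass from bounded functions of $X=X(f)$ to $X$ itself. By the KMS condition, the form $[B,B']_1=(1+\theta)\ev{[B^*,\cL B']}$ is non-negative, and it is invariant under the time evolution. Let $\norm\cdot_1$ be its seminorm. For a real function $B$ of the particle positions, $\norm B_1^2=(1+\theta)\kappa^{-1}\ev{|\nabla B|^2}$. For such $B$, the function $t\mapsto(1+\theta)\ev{[B,X_t]}$ vanishes at $t=0$ and, by Cauchy--Schwarz, has Lipschitz constant at most $\norm B_1\norm X_1$.

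Put $G=(1+\theta)\kappa^{-1}|\nabla X|^2=\kappa^3\sum_j|\nabla\check f|^2(\kappa x_j)$. By \eqref{eq:density}, $\norm{G\Psi}+\norm{X\Psi}\le R^C$. For $B=\sin(\eta X)/\eta$ we find $\norm B_1\le\norm X_1\le R^C$ and
\[
\norm{X-B}_1^2=\ev{(1-\cos\eta X)^2G}\le2\eta\norm{X\Psi}\norm{G\Psi}\le R^C\eta .
\]
Let $|t|\le R$. In $(1+\theta)\ev{[X,X_t]}$ we replace $X$ by $B$. We then replace $X_t$ by $\psi(\cL)X$ with $\psi(x)=e^{itx}\zeta(\eta x)$, which is an average over times of order $\eta$. The total error is at most $R^C\eta^{1/2}$. Lemma \ref{lem:time} with $U=e^{\pm i\eta X}$ gives
\[
(1+\theta)\ev{[B,\psi(\cL)X]}=\big(f,\sL\psi(\sL)f\big)\ev{\cos\eta X}+O\big((R/\eta)^C\kappa^c\big).
\]
The main term is $(f,\sL e^{it\sL}f)+O(R^C\eta)$. We choose $\eta$ as a small power of $\kappa$, and enlarge $R$ to $R\ev t$ for general $t$. The trivial bound $|\chi_f(t)|\le|t|\norm X_1^2$ covers the case where $R\ev t$ is large. Thus
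\[
\big|\chi_f(t)-(f,\sL\sin(t\sL)f)\big|\le(R\ev t)^C\kappa^c\qquad\text{for all }t .
\]
The Laplace transform of the second term is $(f,\sL(\sL-z)^{-1}f)$. By \eqref{eq:res} it equals $\int|f|^2|k|^2(1-1/\epsilon)\,\di k/(2\pi)^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plasmon}]
Since $\epsilon(k,\omega(k))=0$, we have $\sL g_F=g_{\omega F}$ on the Fermi sphere. The normalization gives $(g_F,\sL g_{F'})=\ev{F,F'}$. The operator $\mathsf D(F)=\exp(X(g_F)-X(g_F)^*)$ is of the form $e^{iX(g)}$, with a real symbol $g$ whose positive-frequency part is $-ig_F$. Theorem \ref{thm:main} yields
\[
\big\langle\mathsf D(F)^*e^{it(H-E_0)/\kappa}\mathsf D(F')\big\rangle=\exp\big(-1+\ev{F,e^{it\omega}F'}\big)+O(R^N\kappa^c).
\]
Replace $F,F'$ by $e^{is}F,e^{is'}F'$ and take Fourier coefficients in $s$ and $s'$.
\end{proof}

\end{document}
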